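\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\proj}{proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Non-flat Sets of Finite Length and Their Collinear Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mauldin's conjectures $P_n$ predict that a compact purely unrectifiable planar set of positive and finite length contains arbitrarily many collinear points. We prove all of them for sets that stay non-flat at every small scale, and in a stronger form: in almost every direction there are lines containing arbitrarily many points of the set. This applies to every bilipschitz image of the four-corner Cantor set and to every non-collinear self-similar set of dimension one with the open set condition. For an arbitrary set of finite length, it shows that a bound on the number of collinear points forces flatness along a sequence of scales at almost every point.

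The main step is to show that the high-frequency part of most projections is small in every Gowers norm. We also prove the conjecture of Bell, Fleissner-Kates and Keleti that all but one of the $k$-dimensional projections of a typical code set have measure zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background and motivation}
How often must a line meet a planar set of a given size? Above dimension one the question was settled in 1954 by Marstrand \cite{Mar54}: in almost every direction, many lines meet a Borel set of dimension greater than one in a set of positive dimension. At dimension one this fails, since a line meets a circle at most twice. For purely unrectifiable sets of finite length, Besicovitch \cite{Bes39} had shown in 1939 that almost every line misses the set altogether.

Mauldin \cite{Mau98} asked in 1998 whether unrectifiability nevertheless forces collinear points. His conjecture $P_n$ says that a compact purely unrectifiable set $A\subseteq\RR^2$ with $0<\cH^1(A)<\infty$ meets some line in at least $n+1$ points. He showed that $P_2$ would rule out a Borel set meeting every line in exactly two points. Sets with this property were constructed by Mazurkiewicz in 1914 using the axiom of choice, and the existence of a Borel one is still listed as open in \cite[Problem 5.1]{Bar26}. Bell, Fleissner-Kates and Keleti \cite{BFK26} recently returned to the conjectures $P_n$ in connection with Kakeya-type sets, where collinear points of a code set correspond to concurrent lines.

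We measure the failure of flatness of a measure $\mu$ in the closed ball $B(x,r)$ by
\[
\beta_\mu(x,r)=\inf_{\ell}\ \frac1{r^2}\int_{B(x,r)}\dist(z,\ell)\,d\mu(z),
\]
the infimum being over all lines. We write $\beta_A$ when $\mu=\cH^1|_A$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $A\subseteq\RR^2$ be $\cH^1$-measurable with $\cH^1(A)<\infty$. Suppose that
\begin{equation}\label{e:nonflat}
\liminf_{r\to0}\beta_A(x,r)>0
\end{equation}
for all $x$ in a subset of $A$ of positive length. Then for almost every direction and every $n$, some line in that direction contains at least $n$ points of $A$.
\end{theorem}

So if $A$ has finite length and no $n$ of its points are collinear, then $\liminf_{r\to0}\beta_A(x,r)=0$ almost everywhere on $A$. Mauldin's conjectures predict that $A$ is rectifiable, in which case the full limit is zero. We do not prove this. Sets which are nearly flat, or have very small density, along a sparse sequence of scales are not covered by Theorem~\ref{t:main}. In particular, the full conjectures and the problem of Borel two-point sets remain open.

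We know of no earlier result giving even three collinear points under \eqref{e:nonflat}. Cs\"ornyei and Preiss \cite{CP07} constructed particular sets of finite length that many lines meet in infinite sets. For $n=2$ the question concerns the set of directions spanned by $A$. If $A$ has positive length and is not essentially contained in a line, this set has positive measure when $A$ is rectifiable, by Orponen and Sahlsten \cite{OS11}. It has Hausdorff dimension one in general, by Orponen, Shmerkin and Wang \cite{OSW24}.

The proof counts $n$-tuples lying within $\delta$ of a common line and follows the count as $\delta\to0$. Since the projections of $A$ are singular, the $L^2$ estimates behind Marstrand's theorem give no decay. We use Gowers norms \cite{Gow01} instead. The idea of finding patterns in fractals by such a count is due to {\L}aba and Pramanik \cite{LP09} for three-term progressions and to Carnovale \cite{Car13} for longer ones. They assume suitable Fourier or Gowers decay of a measure, whereas we have to prove it.

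Our starting point is the growth of sumsets of non-flat sets (Section~\ref{s:sums}), a variant of Khalil's flattening theorem \cite[Theorem 1.6]{Kha23}. It gives Fourier decay in most directions. Section~\ref{s:gowers} upgrades this to Gowers uniformity of all orders, by an induction that lowers the order and the scale together. This is in the spirit of Peluse's degree lowering \cite{Pel19}. Sections~\ref{s:stable} and~\ref{s:persist} deduce that a sufficiently large family of nearly collinear tuples survives to the limit. Section~\ref{s:main} produces such a family from Besicovitch's theorem.

\subsection{Definitions and Notation}
\begin{definition}
A compact set $A$ is \emph{Ahlfors $s$-regular} if $\cH^s(A\cap B(x,r))$ is comparable to $r^s$ for $x\in A$ and $0<r\le1$. It is \emph{uniformly disconnected} if there is $c>0$ such that no two distinct points $x,x'\in A$ are joined by a finite chain of points of $A$ with steps at most $c|x-x'|$.
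\end{definition}

\begin{definition}
Following \cite{BFK26}, let $\mathcal C_k([0,1]^d)$ be the space of compact subsets of $[0,1]^k\times[0,1]^d$ that project onto $[0,1]^k$, with the Hausdorff metric. Its elements are \emph{code sets}. A property is \emph{typical} if it holds on a dense $G_\delta$ set.
\end{definition}

For $x=(u,v)\in\RR^2$ put $\pi_a x=v-au$. The pair $(a,b)$ represents the line $\{\pi_ax=b\}$, and
\[
S(a,b,w)=\{x:|\pi_ax-b|\le w\}.
\]
Slopes $a$ lie in $[-1,1)$. We write $\iint$ for the integral over all such $a$ and all $b\in\RR$, and $\iint_\Theta$ when $a$ is restricted to $\Theta$. Lebesgue measure is denoted by $|\cdot|$, and $e(t)=e^{2\pi it}$.

The scales $\delta,\rho,w,\ell$ are always dyadic numbers. Squares are half-open, $z_Q$ is the lower left corner of $Q$, and $\cD_\delta(E)$ is the family of dyadic squares of side $\delta$ that meet $E$. The letter $J$ denotes a dyadic interval in $[-1,1)$.

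\subsection{Further results}
\begin{theorem}[Corollary \ref{c:examples}]
The conclusion of Theorem~\ref{t:main} holds for the following planar sets:
\begin{enumerate}[(1)]
\item self-similar sets of dimension one that satisfy the open set condition and do not lie in a line;
\item uniformly disconnected Ahlfors $1$-regular sets, and so all bilipschitz images of the four-corner Cantor set;
\item products $K_1\times K_2$ of Ahlfors regular subsets of $\RR$ of dimensions $s$ and $1-s$, where $0<s<1$.
\end{enumerate}
\end{theorem}

In case (3) the conclusion reads $\sup_b\#\big((aK_1+b)\cap K_2\big)=\infty$ for almost every $a$. Dimension one cannot be lowered in any of these statements; see Remark~\ref{r:sharp}.

There is also a dual formulation. A code set $A\in\mathcal C_1([0,1])$ codes the lines $\{(ut+v,t):t\in\RR\}$ with $(u,v)\in A$. If $A$ satisfies the hypothesis of Theorem~\ref{t:main}, then almost every horizontal line contains points lying on arbitrarily many coded lines.

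Finally, a short independent argument proves Conjecture 1 of \cite{BFK26}.

\begin{theorem}[Section \ref{s:typical}]\label{t:typical}
For a typical $A\in\mathcal C_k([0,1]^d)$, the orthogonal projection of $A$ onto every $k$-dimensional subspace other than $\RR^k\times\{0\}$ has $k$-dimensional measure zero.
\end{theorem}

\subsection{AI declaration}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\section{Preliminaries}
We first record the hypotheses in a form that survives rescaling. Fix $\beta_0\in(0,1)$. Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $\beta_0$ and on fixed parameters such as $n,k,p,\kappa$. Unless stated otherwise they do not depend on the pair $(\mu,E)$, on the scales, or on the number $M$ below.

\begin{definition}
Let $\mu$ be a Radon measure on $\RR^2$ and $E\subseteq[0,1)^2$ a Borel set. The pair $(\mu,E)$ is \emph{admissible} if
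\[
\mu(B(x,r))\le3r\quad\text{and}\quad\beta_\mu(x,r)\ge\beta_0\qquad(x\in E,\ 0<r\le100).
\]
The \emph{blow-up} of a square $Q$ of side $s\le1$ is the image of $(s^{-1}\mu,E\cap Q)$ under $x\mapsto(x-z_Q)/s$.
\end{definition}

Blow-ups of admissible pairs are admissible, and so is $(\mu,E')$ for every Borel $E'\subseteq E$. From now on $(\mu,E)$ is admissible. Testing $\beta_\mu$ on a line through $x$ gives $\mu(B(x,r))\ge\beta_0r$ for $x\in E$. Consequently, for every square $Q$ of side $r\ge\delta$,
\begin{equation}\label{e:cover}
\mu(E\cap Q)\lesssim r,\qquad \#\cD_\delta(E\cap Q)\lesssim r/\delta .
\end{equation}

\begin{definition}
Fix a smooth $\phi\ge0$ supported in $[-1,1]$ with integral one, and let $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$. For $Z\subseteq\RR^2$ put
\[
F^Z_\delta(a,b)=\int_{E\cap Z}\phi_\delta(b-\pi_ax)\,d\mu(x),\qquad F_\delta=F_\delta^{\RR^2}.
\]
A \emph{$\rho$-column} is a set $[i\rho,(i+1)\rho)\times\RR$ with $i\in\mathbb Z$. Two columns are \emph{separated} if they are neither equal nor adjacent. Define
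\[
\Lambda^n_{\delta,\rho}=\sum_{V_1,\dots,V_n}F_\delta^{V_1}\cdots F_\delta^{V_n},
\]
the sum being over $n$-tuples of pairwise separated $\rho$-columns.
\end{definition}

If $Q$ has side $s$, then $F_\delta^Q(a,\pi_az_Q+sy)$ is the function $F_{\delta/s}(a,y)$ of the blow-up of $Q$.

\begin{lemma}\label{l:basic}
Let $\delta\le\rho\le1$, and let $V$ run over the $\rho$-columns. Then
\begin{enumerate}[(i)]
\item $\iint F_\delta\lesssim1$ and $\sum_V\iint(F^V_\delta)^2\lesssim\log(2\rho/\delta)$;
\item $F_\delta\le2(\Lambda^n_{\delta,\rho})^{1/n}+6n\max_VF^V_\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The integral $\iint\phi_\delta(b-\pi_ax)\phi_\delta(b-\pi_ax')$ is $O(1/\max(\delta,|x-x'|))$. For $x,x'$ in one column it vanishes unless $|x-x'|\lesssim\rho$. So (i) follows from \eqref{e:cover}.

For (ii), suppose that $F_\delta\ge6n\max_VF_\delta^V$ and choose $V_1,\dots,V_n$ in turn. Each choice forbids three columns, so the allowed columns always carry at least half of $F_\delta$. Hence $\Lambda^n_{\delta,\rho}\ge(F_\delta/2)^n$.
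\end{proof}

We need the following uniform version of Besicovitch's theorem.

\begin{lemma}\label{l:bes}
Let $\omega(\delta)$ be the supremum of $|\{(a,b):F_\delta(a,b)>0\}|$ over all admissible pairs. Then $\omega(\delta)\to0$ as $\delta\to0$.
\end{lemma}
\begin{proof}
Otherwise there are pairs $(\mu_i,E_i)$ and $\delta_i\to0$ for which this measure stays bounded below. Pass to a subsequence such that $\overline{E_i}\to E_\infty$ in the Hausdorff metric and $\mu_i\to\mu_\infty$ weakly on $B(0,50)$. The admissibility inequalities hold for $\mu_\infty$ at points of $E_\infty$ when $r\le10$. Thus $\mu_\infty$ and $\cH^1$ are comparable on $E_\infty$, and $\cH^1(E_\infty)<\infty$.

If $E_\infty$ met a $C^1$ curve in positive length, then at a $\mu_\infty$-density point $x$ of the intersection we would have $\beta_{\mu_\infty}(x,r)\to0$. So $E_\infty$ is purely unrectifiable, and $|\pi_aE_\infty|=0$ for almost every $a$ by \cite{Bes39}. Therefore the lines passing within $w$ of $E_\infty$ have measure tending to zero with $w$, a contradiction.
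\end{proof}

\begin{definition}
Let $M\ge1$ and $\eta\ge0$. We say that $E$ is \emph{$(M,\eta)$-thin over $J$ down to $\delta$} if
\[
\#\cD_w\big(E\cap Q\cap S(a,b,w)\big)\le M(r/w)^\eta
\]
whenever $a\in J$, $b\in\RR$, $\delta\le w\le r\le1$ and $Q$ is a dyadic square of side $r$.
\end{definition}

Such a set is also $(M\delta^{-\eta},0)$-thin. The blow-up of a dyadic square of side $r$ is $(M,\eta)$-thin down to $\delta/r$. If $\eta=0$, then $F_\delta(a,b)\lesssim M$ for $a\in J$.

We end with the Gowers norms. For a bounded, compactly supported $f:\RR\to\RR$ and $h\in\RR^k$, let
\[
\Delta_hf(y)=\prod_{\sigma\in\{0,1\}^k}f(y+\sigma\cdot h),\qquad
\|f\|_{U^k}^{2^k}=\int_{\RR^k}\int_\RR\Delta_hf(y)\,dy\,dh .
\]
These are seminorms, with $\|f\|_{U^1}=|\int f|$ and $\|f\|_{U^2}=\|\hat f\|_4$. They satisfy
\begin{equation}\label{e:nest}
\|f\|_{U^{k+m}}^{2^{k+m}}=\int_{\RR^k}\|\Delta_hf\|_{U^m}^{2^m}\,dh .
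\end{equation}
We use two standard consequences of the Cauchy--Schwarz inequality \cite[Chapter 11]{TV06}. The first is
\begin{equation}\label{e:gcs}
\Big|\int_{\RR^k}\int_\RR\prod_\sigma f_\sigma(y+\sigma\cdot h)\,dy\,dh\Big|\le\prod_\sigma\|f_\sigma\|_{U^k}.
\end{equation}
For the second, let $k\ge2$, let $f$ be supported in an interval of length $8$, and let $|B_i|\le1$ with $B_i$ independent of $h_i$. Then
\begin{equation}\label{e:box}
\Big|\int_{[0,1]^k}f(h_1+\dots+h_k)\prod_{i=1}^kB_i(h)\,dh\Big|\lesssim\|f\|_{U^k}.
\end{equation}
Both are usually stated on a compact group; one embeds the supports in a long circle.

\begin{lemma}\label{l:vn}
Let $k,m\ge1$ and $0<\gamma\le1$. Let $f_0$ be supported in $[-4,4]$, and let $|f_i|\le1$ and $|\lambda_i|\ge\gamma$ for $1\le i\le m$. Then
\[
\int_0^1\Big\|f_0\prod_{i=1}^mf_i(\cdot+\lambda_it)\Big\|_{U^k}dt\lesssim\gamma^{-1}\|f_0\|_{U^{k+m+1}} .
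\]
\end{lemma}
\begin{proof}
Consider $\int_\RR\int_\RR 1_{[0,1]}(t)f_0(y)\prod_if_i(y+\lambda_it)\,dy\,dt$. Replace $(y,t)$ by
\[
\Big(y+\sum_{i=0}^mh_i,\ t-\sum_{i=1}^mh_i/\lambda_i\Big)
\]
and average over $h\in[0,1]^{m+1}$. The factor $f_i$ does not depend on $h_i$, and the cutoff does not depend on $h_0$. The integrand vanishes unless $|y|\lesssim1$ and $|t|\lesssim\gamma^{-1}$. By \eqref{e:box} the integral is $O(\gamma^{-1}\|f_0\|_{U^{m+1}})$.

Apply this to the functions $\Delta_hf_i$ and integrate over $h\in[-8,8]^k$. By H\"older's inequality and \eqref{e:nest},
\[
\int_0^1\Big\|f_0\prod_if_i(\cdot+\lambda_it)\Big\|_{U^k}^{2^k}dt\lesssim\gamma^{-1}\|f_0\|_{U^{k+m+1}}^{2^k}.
\]
Another application of H\"older's inequality finishes the proof.
\end{proof}

\section{Non-flat Sets Have Large Sumsets}\label{s:sums}
A sum of many copies of $E$ behaves like a set of dimension greater than one. This is the phenomenon of \cite[Theorem 1.6]{Kha23}. Since we control $\mu$ only around points of $E$, we give a direct proof.

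\begin{proposition}\label{p:sums}
There is an integer $q=q(\beta_0)$ such that for all $\delta\le1$ and $z\in\RR^2$,
\[
\#\{(P_1,\dots,P_q)\in\cD_\delta(E)^q:z_{P_1}+\dots+z_{P_q}=z\}\lesssim\delta^{3/2-q}.
\]
\end{proposition}
\begin{proof}
Let $q$ be large and $\lambda=q^{-1/2}$. Until the last paragraph, constants do not depend on $q$. Choose $m$ with $\lambda^m\le\delta<\lambda^{m-1}$.

For $0\le j\le m$, let $Z_j$ be a maximal $\lambda^j$-separated subset of $E$. Give each point of $Z_{j+1}$ a nearest point of $Z_j$ as its parent. For $x\in\RR^2$, let $z_m(x)$ be a nearest point of $Z_m$, chosen measurably, and let $z_j(x)\in Z_j$ be its ancestors. The \emph{cell} of level $j$ with centre $z'\in Z_j$ is
\[
\{x:z_j(x)=z',\ \dist(x,E)\le\lambda^j\}.
\]
Cells of one level are disjoint, and each lies in a cell of the previous level. Summing a geometric series shows that this cell is contained in $B(z',4\lambda^j)$. If $j<m$, it contains $B(z',\lambda^j/10)$, because $|z_{j+1}(x)-z'|\le\lambda^j/5+3\lambda^{j+1}<\lambda^j/2$ on that ball.

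Let $X$ be distributed according to the normalized restriction of $\mu$ to $\{\dist(\cdot,E)\le1\}$. Let $\cF_j$ be the $\sigma$-algebra that reveals the level-$j$ cell of $X$, and reveals $X$ itself if there is no such cell. Condition on a cell of level $j<m$, and put
\[
Y=\lambda^{-j}\big(\EE[X|\cF_{j+1}]-\EE[X|\cF_j]\big).
\]
Then $Y$ has mean zero and $|Y|\le8$. We have $|X-\EE[X|\cF_{j+1}]|\le8\lambda^{j+1}$. Hence admissibility gives, for each unit vector $\theta$,
\[
\EE|Y\cdot\theta|\ge\beta_0/1200-8\lambda\gtrsim1 .
\]
In particular $|\EE\,e(\zeta\cdot Y)|\le1-c|\zeta|^2$ for $|\zeta|\le c$.

Take independent copies $X_1,\dots,X_q$, and use $\cF_j$ also for the product $\sigma$-algebra. Let $\Omega_j$ be the event that every $X_i$ lies in a level-$j$ cell. Put
\[
T_j=\sum_i\EE[X_i|\cF_j]-z,\qquad W_j=1_{\Omega_j}\big(1+\lambda^{1-j}|T_j|\big)^{-3}.
\]
Condition on $\cF_j$ and assume that $\Omega_j$ holds. Then $D=\lambda^{-j}(T_{j+1}-T_j)$ is a sum of $q$ independent vectors of the kind just described. By Esseen's concentration inequality \cite[Lemma 7.17]{TV06}, $D$ lies in any given unit ball with probability
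\[
\lesssim\int_{|\zeta|\le c}(1-c|\zeta|^2)^q\,d\zeta\lesssim q^{-1}.
\]
As $W_{j+1}\le(1+|\lambda^{-j}T_j+D|)^{-3}$, we get $\EE[W_{j+1}|\cF_j]\lesssim q^{-1}$.

Write $t=\lambda^{1-j}|T_j|$, so that $|\lambda^{-j}T_j|=t\sqrt q$. If $t>\log q$, Hoeffding's inequality gives the better bound
\[
\EE[W_{j+1}|\cF_j]\lesssim(t\sqrt q)^{-3}+e^{-ct^2}\lesssim q^{-1}t^{-3}.
\]
In both cases $\EE[W_{j+1}|\cF_j]\lesssim q^{-1}(\log q)^3W_j$. Fix $q$ so large that the right side, with its constant, is at most $q^{-3/4}W_j=\lambda^{3/2}W_j$. Then $\EE W_m\le\delta^{3/2}$.

Finally choose $x_P\in E\cap P$ for each $P\in\cD_\delta(E)$. To a tuple counted in the statement associate the event that $X_i\in B(x_{P_i},\lambda^m)$ for all $i$. These events have bounded overlap and probability $\gtrsim\delta^q$, and $W_m\gtrsim1$ on each of them. The proposition follows.
\end{proof}

\begin{corollary}\label{c:exp}
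There is $c_0>0$ such that for all $\ell\le1$ and all coefficients $|c_P|\le1$,
\[
\int_{-1}^1\ \sup_{\ell^{-1/2}\le|\xi|\le\ell^{-5/4}}\Big|\ell\sum_{P\in\cD_\ell(E)}c_P\,e(\xi\,\pi_az_P)\Big|\,da\lesssim\ell^{c_0}.
\]
\end{corollary}
\begin{proof}
Let $G(\zeta)=\ell\sum_Pc_Pe(\zeta\cdot z_P)$, and write $G^q=\sum_zC(z)e(\zeta\cdot z)$. By \eqref{e:cover}, $\sum_z|C(z)|\lesssim1$. For $\ell\le w\le1$, apply Proposition~\ref{p:sums} at scale $w$ and then \eqref{e:cover}. This shows that the sum of $|C(z)|$ over a ball of radius $w$ is $O(w^{3/2})$. Integrating against a majorant with Fourier support in $B(0,1/R)$, we obtain for $R\ge1$
\[
\int_{|\zeta|\le4R}|G|^{2q}\lesssim R^2\max(\ell,R^{-1})^{3/2}.
\]
Substitute $\zeta=\xi(-a,1)$, which has Jacobian $|\xi|$. The $\xi$-derivative of $G(\xi(-a,1))$ is a bounded combination of two sums of the same form as $G$. So the one-dimensional Sobolev inequality gives
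\[
\int_{-1}^1\sup_{R\le|\xi|\le2R}|G(\xi(-a,1))|^{2q}\,da\lesssim R\max(\ell,R^{-1})^{3/2}.
\]
The sum over the relevant dyadic $R$ is $O(\ell^{1/4})$. Take $c_0=1/(8q)$.
\end{proof}

\section{Most Projections are Gowers Uniform}\label{s:gowers}
The high-frequency part of a projection need not be small in $L^2$. We show that it is small in every Gowers norm, on average over the slope.

\begin{theorem}\label{t:gowers}
For each $k\ge1$ there are $C_k,c_k>0$ with the following property. Let $L$ be a power of two, and let $E$ be $(M,0)$-thin over $J$ down to $1/L$. Put $g_a(y)=F_{1/L}(a,y)-F_{2/L}(a,y)$. Then
\[
\int_J\|g_a\|_{U^k}\,da\lesssim M^{C_k}L^{-c_k}.
\]
\end{theorem}
\begin{proof}
The function $g_a$ is supported in $[-4,4]$ and is $O(M)$ for $a\in J$. It has integral zero, which settles the case $k=1$. Let $k\ge2$, assume the result for $k-1$, and put $m=k-2$. If $m=0$, then $\Delta_h$ is the identity and integrals over $h$ are omitted.

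Let $K$ be the largest power of two not exceeding $L^\theta$, where $\theta\in(0,1/2)$ will be chosen small. Put $\ell=K/L$. For $P\in\cD_\ell(E)$, let $g_{P,a}$ be the function $g_a$ of the blow-up of $P$, with $K$ in place of $L$. Then
\[
g_a=\sum_Pf_P,\qquad f_P(y)=g_{P,a}\big((y-\pi_az_P)/\ell\big).
\]
For $a\in J$, an interval of length $\ell$ meets the supports of $O(M)$ of the $f_P$.

\emph{Step 1: reduction to Fourier coefficients.} For $h\in[-8,8]^m$ put
\[
\Phi_{a,h}(y)=\sum_P(\Delta_hg_{P,a})\big((y-\pi_az_P)/\ell\big).
\]
We claim that for $a\in J$,
\begin{equation}\label{e:diag}
\|g_a\|_{U^k}^{2^k}\lesssim M^C\int\|\Phi_{a,h}\|_{U^2}^4\,dh .
\end{equation}
This is trivial if $m=0$. Otherwise fix $s,t\in\RR$ and write $\Delta_{(s,t)}g_a=\sum_{\mathbf P}G_{\mathbf P}$, where
\[
G_{\mathbf P}(y)=f_{P_1}(y)f_{P_2}(y+s)f_{P_3}(y+t)f_{P_4}(y+s+t).
\]
Each $G_{\mathbf P}$ is supported in an interval of length $8\ell$. An interval of length $\ell$ meets the supports of $O(M^4)$ nonzero $G_{\mathbf P}$.

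Expand $\|\sum_{\mathbf P}G_{\mathbf P}\|_{U^m}^{2^m}$ into terms with one index $\mathbf P$ at each vertex of $\{0,1\}^m$. In a nonzero term, the supports lie near the vertices of a parallelepiped. Given the index at one vertex, there are $O(M^4/\ell)^m$ choices at its $m$ neighbours, and then $O(M^C)$ choices at the other vertices. By \eqref{e:gcs} and the inequality of arithmetic and geometric means,
\[
\|\Delta_{(s,t)}g_a\|_{U^m}^{2^m}\lesssim M^C\ell^{-m}\sum_{\mathbf P}\|G_{\mathbf P}\|_{U^m}^{2^m}.
\]
Integrate in $s$ and $t$. By \eqref{e:nest}, the left side becomes $\|g_a\|_{U^k}^{2^k}$. After exchanging the order of integration, the sum on the right becomes
\[
\int_{\RR^m}\Big\|\sum_P\Delta_hf_P\Big\|_{U^2}^4\,dh=\ell^m\int\|\Phi_{a,h}\|_{U^2}^4\,dh.
\]
This proves \eqref{e:diag}.

Since $\Phi_{a,h}=O(M^C)$ has bounded support, $\|\Phi_{a,h}\|_{U^2}^4\lesssim M^C\|\widehat\Phi_{a,h}\|_\infty$. Moreover
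\[
\widehat\Phi_{a,h}(\xi)=\ell\sum_Pc_P(a,\ell\xi)\,e(-\xi\,\pi_az_P),\qquad c_P(a,\tau)=\widehat{\Delta_hg_{P,a}}(\tau).
\]

\emph{Step 2: low frequencies.} If $|\xi|\le\ell^{-1/2}$ and $a\in J$, then $c_P(a,\ell\xi)=\int\Delta_hg_{P,a}+O(M^C\ell^{1/2})$. By Cauchy--Schwarz and \eqref{e:nest},
\[
\int\Big|\int\Delta_hg_{P,a}(y)\,dy\Big|\,dh\lesssim\|g_{P,a}\|_{U^{k-1}}^{2^m}\lesssim M^C\|g_{P,a}\|_{U^{k-1}}.
\]
There are $O(1/\ell)$ squares $P$, and the induction hypothesis applies to their blow-ups. Hence
\[
\int_J\int\sup_{|\xi|\le\ell^{-1/2}}|\widehat\Phi_{a,h}(\xi)|\,dh\,da\lesssim M^C\big(\ell^{1/2}+K^{-c_{k-1}}\big).
\]

\emph{Step 3: high frequencies.} Fix $h$. For all $a\in[-1,1]$, the function $g_{P,a}(y)$ and its first derivatives in $a$ and $y$ are $O(K^2)$. Put $B=2^{m+1}$. Then $c_P$ and its first derivatives are $O(K^B)$, and $|c_P(a,\tau)|\lesssim K^B/|\tau|$. In particular $|\widehat\Phi_{a,h}(\xi)|\lesssim K^{-1}$ when $|\ell\xi|\ge K^{B+1}$.

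For the remaining $\xi$, take a $K^{-B-1}$-net in $[-1,1]\times[-K^{B+1},K^{B+1}]$. It has $O(K^{3B+3})$ points $(a',\tau')$, and
\[
|\widehat\Phi_{a,h}(\xi)|\lesssim K^{-1}+\sum_{(a',\tau')}\Big|\ell\sum_Pc_P(a',\tau')\,e(-\xi\,\pi_az_P)\Big|.
\]
The coefficients on the right no longer depend on $a$ or $\xi$. If $\theta$ is small, then $K^{B+1}\le\ell^{-1/4}$, and Corollary~\ref{c:exp} gives
\[
\int_J\sup_{|\xi|\ge\ell^{-1/2}}|\widehat\Phi_{a,h}(\xi)|\,da\lesssim K^{-1}+K^{4B+3}\ell^{c_0}.
\]
For small $\theta$, the bounds in Steps 2 and 3 are $O(M^CL^{-c})$ with $c>0$. Now use \eqref{e:diag} and H\"older's inequality.
\end{proof}

\section{Counts of Collinear Tuples are Stable}\label{s:stable}
We next compare the counts at two consecutive scales. It will be essential that the gain is a power of $\delta/\rho$, with only a logarithmic loss in $\rho$ itself.

\begin{proposition}\label{p:stable}
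For each $n\ge2$ there are $C,c>0$ such that the following holds. If $\delta\le\rho\le1$ and $E$ is $(M,0)$-thin over $J$ down to $\delta$, then
\[
\int_J\Big|\int_\RR\big(\Lambda^n_{\delta,\rho}-\Lambda^n_{2\delta,\rho}\big)\,db\Big|\,da\lesssim M^C(\delta/\rho)^c\log^n(2/\delta).
\]
\end{proposition}
\begin{proof}
By telescoping, the difference is a sum of $n$ expressions
\[
\sum_{V_0,\dots,V_{n-1}}\big(F_\delta^{V_0}-F_{2\delta}^{V_0}\big)\prod_{i=1}^{n-1}F_{\delta_i}^{V_i},\qquad\delta_i\in\{\delta,2\delta\}.
\]
Split each according to the dyadic numbers $d_i\in[\rho,1]$ with $d_i\le\dist(V_i,V_0)<2d_i$. There are $O(\log^n(2/\delta))$ patterns. Fix one, and relabel so that $d_1\le\dots\le d_{n-1}$.

\emph{Choice of an intermediate scale.} Let $\eps=\min(1,c_1,\dots,c_{2n})/(2n^2)$, with $c_k$ from Theorem~\ref{t:gowers}. Put $L_0=(\rho/\delta)^{1/3}$ and $L_{s+1}=L_s^{\eps/2}$. The intervals $(L_s^\eps,L_s^2)$, $0\le s<n$, are disjoint, so one of them contains none of the ratios $d_{i+1}/d_i$. Round that $L_s$ down to a power of two $L$, and put $\ell=L\delta$. Then
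\[
(\rho/\delta)^{c'}\lesssim L\le(\rho/\delta)^{1/3}
\]
for a constant $c'>0$. The indices $1,\dots,n-1$ split into consecutive \emph{blocks}. Within a block the ratios $d_{i+1}/d_i$ are $O(L^\eps)$, and between blocks they are at least $L^2$.

For $Q\in\cD_\ell(E)$ define
\[
g_{Q,a}(y)=(F^Q_\delta-F^Q_{2\delta})(a,\pi_az_Q+\ell y),\qquad p_{i,Q,a}(y)=F_{\delta_i}^Q(a,\pi_az_Q+\ell y).
\]
These functions are supported in $[-4,4]$. For $a\in J$ they are $O(M)$, and their derivatives in $a$ and $y$ are $O(ML)$.

Consider tuples $Q_0,\dots,Q_j\in\cD_\ell(E)$ such that the first coordinates of $z_{Q_i}$ and $z_{Q_0}$ differ by between $d_i$ and $4d_i$, for $1\le i\le j$. Put $t_i(a)=\pi_a(z_{Q_0}-z_{Q_i})/\ell$, and sum over these tuples:
\[
\Sigma_{j,k}(a)=\ell\sum_{Q_0,\dots,Q_j}\Big\|g_{Q_0,a}\prod_{i=1}^jp_{i,Q_i,a}(\cdot+t_i(a))\Big\|_{U^k}.
\]
Splitting the columns into squares shows that our pattern contributes at most $\int_J\Sigma_{n-1,1}$. For each $Q_0$ and $a$ only $O(M^j)$ terms are nonzero, so $\Sigma_{n-1,1}\lesssim M^{2n}$. We may therefore assume that $|J|\ge L^{-2}$.

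\emph{Removal of the farthest block.} Let $\{j'+1,\dots,j\}$ be a block, and put $k'=k+j-j'+1$. We claim that
\begin{equation}\label{e:block}
\int_J\Sigma_{j,k}\lesssim M^CL^{n\eps}\int_J\Sigma_{j',k'}+M^CL^{-1}.
\end{equation}
Partition $J$ into dyadic intervals $I$ of length $\ell/d_j\le L^{-2}$, and fix $a_0\in I$. Each $t_i$ is affine, and across $I$ it changes by an amount between $d_i/d_j$ and $4d_i/d_j$. So if a term is nonzero somewhere on $I$, then $|t_i(a_0)|\lesssim1$ for all $i$. Given $Q_0$, this leaves $O(M)$ choices for each $Q_i$.

In such a term, replace $g_{Q_0,a}$ and all the $p_{i,Q_i,a}$ by their values at $a_0$. For $i\le j'$, also replace $t_i(a)$ by $t_i(a_0)$, a change of $O(L^{-2})$. The function inside the norm changes by $O(M^n/L)$ uniformly. It now has the form
\[
f_0\prod_{j'<i\le j}p_{i,Q_i,a_0}(\cdot+t_i(a)),
\]
where $f_0$ is the function appearing in $\Sigma_{j',k'}(a_0)$. The remaining $t_i$ change by $\gtrsim L^{-n\eps}$ across $I$. By Lemma~\ref{l:vn}, the average of the norm over $a\in I$ is $O(M^nL^{n\eps}\|f_0\|_{U^{k'}})$. Summing over the tuples gives
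\[
\frac1{|I|}\int_I\Sigma_{j,k}\lesssim M^CL^{n\eps}\,\Sigma_{j',k'}(a_0)+M^CL^{-1}.
\]
Average over $a_0\in I$ and sum over $I$ to get \eqref{e:block}.

Applying \eqref{e:block} to all the blocks, from the last to the first, we find $k\le2n$ with
\[
\int_J\Sigma_{n-1,1}\lesssim M^CL^{n^2\eps}\Big(\int_J\Sigma_{0,k}+L^{-1}\Big).
\]
Theorem~\ref{t:gowers}, applied to the blow-ups of the $O(1/\ell)$ squares $Q_0$, gives $\int_J\Sigma_{0,k}\lesssim M^{C_k}L^{-c_k}$. By the choice of $\eps$, the total is $O(M^CL^{-c})$ with $c>0$.
\end{proof}

\section{Nearly Collinear Tuples Persist}\label{s:persist}
To use Proposition~\ref{p:stable}, we make $E$ thin by deleting a small part that depends on the slope. The deletion has to be repeated infinitely often, and a moment estimate will control its cost.

\begin{lemma}\label{l:prune}
Let $N\ge2$ be a power of two, $K\ge1$ an integer and $\eta>0$. For each $J$ of length $1/N$ there is a Borel set $E_J\subseteq E$ that is $(O(N^2),\eta)$-thin over $J$ down to $N^{-K}$, such that
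\[
\sum_J|J|\,\mu(E\setminus E_J)\lesssim KN^{-\eta}\log N .
\]
The constants do not depend on $N$ or $K$.
\end{lemma}
\begin{proof}
Let $w=N^{-j}$ with $1\le j\le K$, and let $P,P'\in\cD_w(E)$ lie in the same dyadic square of side $Nw$. Call them \emph{$J$-aligned} if $|\pi_a(z_P-z_{P'})|\le6w$ for some $a\in J$. This happens for $O\big(Nw/\max(w,|z_P-z_{P'}|)\big)$ intervals $J$. By \eqref{e:cover}, the sum of this quantity over $P'$ is $O(N\log N)$.

Call $P$ \emph{$J$-bad} if it is $J$-aligned with more than $N^\eta$ squares. Each $P$ is bad for $O(N^{1-\eta}\log N)$ intervals. Remove from $E$ all $J$-bad squares of all $K$ levels, and call the remainder $E_J$. The measure bound follows.

Two squares of side $w$ that have the same parent and meet $S(a,b,w)$, with $a\in J$, are $J$-aligned. So by induction on the level, $E_J$ satisfies the thinness inequality with $M=1$ when $r$ and $w$ are powers of $1/N$. For other scales, round $r$ down and $w$ up to such powers. By \eqref{e:cover} each rounding costs a factor $O(N)$. If no such power lies in $[w,r]$, then \eqref{e:cover} alone suffices.
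\end{proof}

The next proof follows the broad--narrow method of Bourgain and Guth \cite{BG11}.

\begin{lemma}\label{l:moment}
For each integer $p\ge2$ there are $\eta_p,C>0$ such that, if $E$ is $(M,\eta_p)$-thin over $J$ down to $\delta$, then
\[
\iint_JF_\delta^p\lesssim M^C\log^C(2/\delta).
\]
\end{lemma}
\begin{proof}
Fix $M$ and $J$. Let $I(k)$ be the supremum of the left side over all such pairs with $\delta=2^{-k}$. It is $O(1)$ for $k\le8$. For $k>8$ put $\rho=2^{-\lfloor k/2\rfloor}$ and $\delta^*=2^{-\lfloor3k/4\rfloor}$. A strip $S(a,b,\delta)$ meets $O(1)$ dyadic squares of side $\rho$ in each $\rho$-column. So Lemma~\ref{l:basic}(ii) gives
\[
F_\delta^p\lesssim\Lambda^p_{\delta,\rho}+\sum_{Q\in\cD_\rho(E)}(F^Q_\delta)^p.
\]
By blowing up, the integral of the last sum is $O(I(\lceil k/2\rceil))$.

Apply Proposition~\ref{p:stable} at the scales between $\delta$ and $\delta^*$, and note that $\Lambda^p_{\delta^*,\rho}\le F_{\delta^*}^p$. We get
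\[
\iint_J\Lambda^p_{\delta,\rho}\le I(\lfloor3k/4\rfloor)+O\big((M\delta^{-\eta_p})^C\delta^{c/4}k^{p+1}\big).
\]
For small $\eta_p$ the error is $O(M^C)$. Thus
\[
I(k)\lesssim I(\lfloor3k/4\rfloor)+I(\lceil k/2\rceil)+M^C.
\]
By induction, $I(k)$ is at most $M^C$ times a fixed polynomial in $k$.
\end{proof}

\begin{proposition}\label{p:persist}
For $n\ge2$ and $\kappa\in(0,1)$ there are $\eps,\delta_0>0$ with the following property. Let $\Theta\subseteq[-1,1)$ be measurable, $\delta\le\delta_0$ and $\delta^{1-\kappa}\le\rho\le1$. Suppose that
\[
\iint_\Theta\min(\Lambda^n_{\delta,\rho},1)\ge\delta^\eps .
\]
Then for every $\gamma>0$,
\[
\iint_\Theta\min(\Lambda^n_{w,\rho},w^{-\gamma})\ge\delta^\eps/8
\]
for all $w$ below a threshold that depends only on $\gamma,\delta,n,\kappa$ and $\beta_0$.
\end{proposition}
\begin{proof}
Let $C,c$ be the constants of Proposition~\ref{p:stable}, and let $C'$ be the exponent in Lemma~\ref{l:moment} for $p=2n$. Choose $0<\eta\le\min(1,\eta_{2n})$ and integers $D,T\ge2$ with
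\[
C\eta\le c\kappa/4,\qquad Dc\kappa/2\ge2C+3,\qquad T\eta/2\ge2C'+6.
\]
Put $\eps=\eta/(8nD)$. Let $N_1$ be the largest power of two with $N_1^D\le1/\delta$, and let $N_{k+1}=N_k^T$. Put $\delta_1=\delta$, and $\delta_k=N_k^{-(D+k)}$ for $k\ge2$.

Apply Lemma~\ref{l:prune} with $N=N_k$ and $K=T(D+k+1)$, so that $N_k^{-K}=\delta_{k+1}$ and $K\lesssim\log N_k$. Let $E_k(a)$ be the intersection of the sets obtained at stages $1,\dots,k$ for the intervals containing $a$, and let $E_0(a)=E$. On each $J$ of length $1/N_k$, the set $E_k(a)$ is constant and is $(O(N_k^2),\eta)$-thin over $J$ down to $\delta_{k+1}$. Moreover
\begin{equation}\label{e:deleted}
\int_{-1}^1\mu\big(E_{k-1}(a)\setminus E_k(a)\big)\,da\lesssim N_k^{-\eta/2}.
\end{equation}

Write $F_{k,w}$ and $\Lambda_{k,w}$ for $F_w$ and $\Lambda^n_{w,\rho}$ computed with $E_k(a)$ in place of $E$. Put $\lambda_k(w)=\iint_\Theta\Lambda_{k,w}$. Expanding the product gives
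\begin{equation}\label{e:loss}
0\le\Lambda_{k,w}-\Lambda_{k+1,w}\le n\,(F_{k,w}-F_{k+1,w})\,F_{k,w}^{n-1}.
\end{equation}

\emph{The first deletion.} The set where $F_\delta>\delta^{-2\eps}$ has measure $O(\delta^{2\eps})$. Off this set we use \eqref{e:loss} and \eqref{e:deleted}. Since $N_1^{-\eta/2}\lesssim\delta^{4n\eps}$, we get
\[
\lambda_1(\delta)\ge\delta^\eps-O(\delta^{2\eps})-O(\delta^{-2n\eps}\delta^{4n\eps})\ge\delta^\eps/2
\]
if $\delta_0$ is small.

\emph{Refining the scale.} Let $\delta_{k+1}\le w\le\delta_k$. Every $w'\le\delta$ satisfies $w'/\rho\le(w')^\kappa$. Proposition~\ref{p:stable}, applied on the $2N_k$ intervals $J$, gives
\[
|\lambda_k(w)-\lambda_k(\delta_k)|\lesssim N_k\sum_{w'\le\delta_k}\big(N_k^2(w')^{-\eta}\big)^C(w')^{c\kappa}\log^n(2/w')\lesssim N_k^{2C+1}\delta_k^{c\kappa/2}\le N_k^{-2}.
\]
In the same range, Lemma~\ref{l:moment} and the bound $\log(1/\delta_{k+1})\lesssim\log^2N_k$ give
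\begin{equation}\label{e:mom}
\iint F_{k,w}^{2n}\lesssim N_k^{2C'+2}.
\end{equation}

\emph{The later deletions.} Take $w=\delta_{k+1}$ in \eqref{e:loss}. By Cauchy--Schwarz, \eqref{e:deleted} and \eqref{e:mom},
\begin{align*}
\lambda_k(w)-\lambda_{k+1}(w)&\le n\Big(\iint(F_{k,w}-F_{k+1,w})\Big)^{1/2}\Big(\iint F_{k,w}^{2n-1}\Big)^{1/2}\\
&\lesssim\big(N_{k+1}^{-\eta/2}N_k^{2C'+2}\big)^{1/2}\le N_k^{-2}.
\end{align*}

The sum of all the errors is $O(N_1^{-2})=O(\delta^{2\eps})$. So if $\delta_0$ is small, then $\lambda_k(w)\ge\delta^\eps/4$ for all $k$ and all $\delta_{k+1}\le w\le\delta_k$.

It remains to truncate. For $k\ge2$, \eqref{e:mom} shows that the integral of $\Lambda_{k,w}$ over the set where it exceeds $w^{-\gamma}$ is at most
\[
w^\gamma\iint F_{k,w}^{2n}\lesssim w^{\gamma-(2C'+2)/(D+k)}.
\]
This tends to zero with $w$, because $k\to\infty$. Since $\Lambda^n_{w,\rho}\ge\Lambda_{k,w}$, the proof is complete.
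\end{proof}

\section{Non-flat Sets Contain Arbitrarily Many Collinear Points}\label{s:main}
We apply Proposition~\ref{p:persist} twice. First we use it with $n=2$, to show that every scale contributes a fixed amount of collinear pairs. These contributions then add up to give many points on one line.

\begin{lemma}\label{l:pairs}
Let $\Theta\subseteq[-1,1)$ be measurable, and suppose that $m=|\Theta|\,\mu(E)>0$. There are $c_*,C_*>0$, depending only on $m$ and $\beta_0$, with the following property. For every $\gamma>0$ and all sufficiently small $\delta$, there is a function $H(a,b)$ with
\[
0\le H\le C_*F_\delta^2,\qquad\iint_\Theta H\ge c_*\log(1/\delta),\qquad\iint H^2\le\delta^{-\gamma}.
\]
\end{lemma}
\begin{proof}
We shall choose large integers $j_0<j_1$, in this order and depending only on $m$ and $\beta_0$. Let $w\le2^{-j_1-4}$. On triples $(x,a,b)\in E\times\Theta\times\RR$ consider the measure $\phi_w(b-\pi_ax)\,d\mu(x)\,da\,db$, which has mass $m$.

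\emph{Finding pairs.} Let $Q(x)$ be the dyadic square of side $2^{j_1}w$ containing $x$. By blowing up these squares, we see that the triples with $F_w^{Q(x)}(a,b)\le K$ have mass $O(K\omega(2^{-j_1}))$. Given $K$, Lemma~\ref{l:bes} allows us to choose $j_1$ so that this is at most $m/2$.

Let $h_j(x,a,b)$ be the contribution to $F_w(a,b)$ of the points whose horizontal distance from $x$ lies in $[2^jw,2^{j+1}w)$. Points at horizontal distance less than $2^{j_0}w$ contribute at most $C2^{j_0}$. Take $K=C2^{j_0}+1$. Then triples of mass at least $m/2$ satisfy $\sum_{j_0\le j<j_1}h_j\ge1$. As $\sum_{j\ge j_0}j^{-2}\le1$, there is $j\in[j_0,j_1)$ such that the triples with $h_j\ge j^{-2}$ have mass at least $m/(2j^2)$.

Put $s=2^{j+4}w$. For each $R_0\in\cD_{s/2}(E)$, let $R$ be the concentric square of side $s$. Cut $R$ into $32$ equal vertical slices. For any scale $w'$, let $\Gamma^R_{w'}$ be the sum of $F_{w'}^VF_{w'}^{V'}$ over ordered pairs of slices that are neither equal nor adjacent. After a change of variable in $b$, this is the function $\Lambda^2_{w'/s,1/32}$ of the blow-up of $R$. Put
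\[
G_R(a,b)=\int_{E\cap R_0}1_{\{h_j\ge j^{-2}\}}\,\phi_w(b-\pi_ax)\,d\mu(x).
\]
If $x\in R_0\cap S(a,b,w)$, then the points contributing to $h_j(x,a,b)$ lie in $R$, at horizontal distance at least $s/16$ from $x$. Hence $\Gamma_w^R\ge j^{-2}G_R$. Also $G_R\le F_w^R$, so Lemma~\ref{l:basic}(i) gives
\[
\iint G_R\lesssim s,\qquad\iint G_R^2\lesssim js.
\]
There are $O(1/s)$ squares $R$, and $\sum_R\iint_\Theta G_R\ge m/(2j^2)$. So there is a family $\mathcal R_w$ of $\gtrsim mj^{-2}/s$ squares, each with $\iint_\Theta G_R\gtrsim mj^{-2}s$. For these, Cauchy--Schwarz gives
\[
\frac1s\iint_\Theta\min(\Gamma^R_w,1)\ge\frac1{sj^2}\iint_\Theta\frac{G_R}{1+G_R}\ge\frac1{sj^2}\cdot\frac{(\iint_\Theta G_R)^2}{\iint G_R(1+G_R)}\gtrsim m^2j^{-7}.
\]

\emph{Refining the pairs.} Let $\eps,\delta_0$ be given by Proposition~\ref{p:persist} for $n=2$ and $\kappa=1/2$. Choose $j_0\ge6$ so large that, for all $j\ge j_0$, we have $2^{-j-4}\le\delta_0$ and the last lower bound exceeds $2^{-(j+4)\eps}$. The proposition then applies to the blow-up of every $R\in\mathcal R_w$.

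Now fix $\gamma$, let $\delta$ be small, and let $\delta^{1/2}\le w\le2^{-j_1-4}$. Since $\delta/s\le\delta^{1/2}$, and $j$ takes finitely many values, the proposition gives
\[
\sum_{R\in\mathcal R_w}\iint_\Theta\min(\Gamma^R_\delta,\delta^{-\gamma/2})\ge c_1,
\]
where $c_1>0$ depends only on $m$ and $\beta_0$. Sum over these dyadic $w$, and define
\[
H=\sum_w\sum_{R\in\mathcal R_w}\min(\Gamma^R_\delta,\delta^{-\gamma/2}).
\]
Then $\iint_\Theta H\ge c_*\log(1/\delta)$. A pair of points counted in $\Gamma_\delta^R$ has horizontal distance between $s/32$ and $s$. So each pair is counted $O(j_1)$ times, and $H\le C_*F_\delta^2$. Finally,
\[
\min(\Gamma^R_\delta,\delta^{-\gamma/2})\le\delta^{-\gamma/4}(\Gamma_\delta^R)^{1/2}\le\delta^{-\gamma/4}F^R_\delta.
\]
Thus $H\lesssim\delta^{-\gamma/4}\log(1/\delta)F_\delta$, and Lemma~\ref{l:basic}(i) gives $\iint H^2\le\delta^{-\gamma}$ for small $\delta$.
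\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\mu=\cH^1|_A$. We have $\limsup_{r\to0}\mu(B(x,r))/2r\le1$ almost everywhere \cite[Theorem 6.2]{Mat95}. So there are $\beta_0,r_0>0$ and a compact $E\subseteq A$ of positive length on which the two admissibility inequalities hold for $r\le r_0$. After shrinking $E$ and applying a homothety, $(\mu,E)$ is admissible. By interchanging the coordinates, it is enough to treat slopes in $[-1,1)$.

Fix $n\ge2$. The slopes of the lines containing $n$ points of $E$ form an $F_\sigma$ set. Suppose that its complement contains a compact set $\Theta$ with $|\Theta|>0$. Take $c_*,C_*$ from Lemma~\ref{l:pairs}.

Let $\kappa\in(0,1)$, let $\rho$ be the smallest dyadic number that is at least $\delta^{1-\kappa}$, and put
\[
\cL=\{(a,b):a\in\Theta,\ \Lambda^n_{\delta,\rho}(a,b)\ge1\}.
\]
If $a\in\Theta$ and $(a,b)\notin\cL$, then $F_\delta\le2+6n\max_VF_\delta^V$ by Lemma~\ref{l:basic}(ii). As $F_\delta$ has bounded support, Lemma~\ref{l:basic}(i) gives
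\[
\iint_\Theta1_{\cL^c}F_\delta^2\le Cn^2\big(\kappa\log(1/\delta)+1\big),
\]
with $C$ independent of $\kappa$. Fix $\kappa$ so small that $C_*Cn^2\kappa\le c_*/4$. Let $\eps$ be given by Proposition~\ref{p:persist} for this $n$ and $\kappa$.

Apply Lemma~\ref{l:pairs} with $\gamma=\eps$. For small $\delta$ we obtain
\[
1\le\tfrac12c_*\log(1/\delta)\le\iint1_\cL H\le|\cL|^{1/2}\delta^{-\eps/2}.
\]
So $|\cL|\ge\delta^\eps$, and the hypothesis of Proposition~\ref{p:persist} holds. Fix one such $\delta\le\delta_0$, and with it $\rho$.

For every small $w$ there are now $a\in\Theta$ and $b$ with $\Lambda^n_{w,\rho}(a,b)>0$. The strip $S(a,b,w)$ then contains $n$ points of $E$ at mutual distances at least $\rho$. Let $w\to0$. By compactness of $E$ and $\Theta$, some line with slope in $\Theta$ contains $n$ distinct points of $E$. This contradicts the choice of $\Theta$. Taking the union of the exceptional null sets over $n$ completes the proof.
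\end{proof}

\begin{corollary}\label{c:examples}
Condition \eqref{e:nonflat} holds at every point of $A$, and $0<\cH^1(A)<\infty$, in each of the following cases:
\begin{enumerate}[(1)]
\item $A$ is a self-similar set of dimension one with the open set condition, and does not lie in a line;
\item $A$ is uniformly disconnected and Ahlfors $1$-regular;
\item $A=K_1\times K_2$ for Ahlfors regular $K_1,K_2\subseteq\RR$ of dimensions $s,1-s\in(0,1)$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1), $A$ is Ahlfors $1$-regular, and $\inf_\ell\int_A\dist(z,\ell)\,d\cH^1(z)>0$. Every small ball $B(x,r)$ centred on $A$ contains a similar copy of $A$ with ratio comparable to $r$. This gives \eqref{e:nonflat}.

In (2), suppose that $\beta_A(x,r_i)\to0$. By regularity, $A\cap B(x,r_i/2)$ lies within $o(r_i)$ of a line. After rescaling, a subsequence of these sets converges to a compact subset of a line. The limit carries a nonzero measure of linear growth, so it has positive length. Near a density point it contains chains whose steps are arbitrarily small compared with the distance between their endpoints. Then so does $A$, a contradiction.

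An Ahlfors regular subset of $\RR$ of dimension less than one is uniformly disconnected. Indeed, a chain with relative steps $c$ would produce $\gtrsim1/c$ points at mutual relative distance at least $c$, which regularity forbids for small $c$. Projecting chains to a coordinate shows that $K_1\times K_2$ is uniformly disconnected. It is also $1$-regular, so (3) follows from (2).
\end{proof}

\begin{remark}\label{r:sharp}
Let $0<s<1$, let $N$ be large, and put $t=N^{-2/s}$. The set
\[
A=\Big\{\sum_{j\ge1}t^jx_j:x_j\in\{0,\dots,N-1\}^2\Big\}
\]
is self-similar, Ahlfors $s$-regular, uniformly disconnected and a product. The dimension of $A-A$ is at most $\log(4N^2)/\log(1/t)$, which is less than one. So almost every projection of $A$ is injective. The analogue of Theorem~\ref{t:main} therefore fails in every dimension below one, already for $n=2$.
\end{remark}

\section{Typical Code Sets Have Null Projections}\label{s:typical}
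Theorem~\ref{t:typical} was proved in \cite[Section 10]{BFK26} for almost every subspace, where the case $k=d=1$ is credited to K\'atay. The argument below is of the venetian blind type used by Talagrand \cite{Tal80}. The point is that one approximation handles a whole neighbourhood of subspaces, whose size does not depend on the accuracy of the approximation.

\begin{proof}[Proof of Theorem~\ref{t:typical}]
Fix $\eps>0$ and a $k$-dimensional subspace $W_0\ne\RR^k\times\{0\}$. Then $W_0^\perp$ contains a vector $(x_0,y_0)$ with $x_0\neq0$. Choose a linear map $T:\RR^k\to\RR^d$ with $Tx_0=y_0$. The $k$-dimensional Jacobian $j(W)$ of $x\mapsto\proj_W(x,Tx)$ is continuous in $W$ and vanishes at $W_0$. Let $U$ be a compact neighbourhood of $W_0$ on which $j<\eps$, and put
\[
\mathcal G=\{A\in\mathcal C_k([0,1]^d):|\proj_WA|<\eps\text{ for all }W\in U\}.
\]
The function $(A,W)\mapsto|\proj_WA|$ is upper semicontinuous and $U$ is compact, so $\mathcal G$ is open.

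To see that $\mathcal G$ is dense, fix $A$ and tile $[0,1]^k$ by small closed cubes. Over each cube, place a translate of the graph of $T$ that lies in $[0,1]^{k+d}$ and is close to a point of $A$ above that cube. Add a fine finite net of $A$. The resulting code set is as close to $A$ as we wish. Its projection onto $W$ has measure at most $j(W)$, so it belongs to $\mathcal G$.

For each $\eps=1/i$, the interiors of countably many such $U$ cover all the subspaces in question. The intersection of the corresponding sets $\mathcal G$ is the required dense $G_\delta$ set.
\end{proof}

\end{document}
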